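\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\C}{\mathcal C}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}

\begin{document}

\title{Growth of the simple closed geodesics in a homology class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the simple closed geodesics that lie in a given primitive homology class of a closed hyperbolic surface of genus $g\ge2$. Their number up to length $L$ is a regularly varying function of $L$, whose exponent depends only on $g$ and lies strictly between $6g-7$ and $6g-6$. The analogous result holds with cusps. We deduce it from a ratio theorem for a horosphere in a cover of moduli space of infinite volume.
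\end{abstract}

\section*{Introduction}

This paper is about a question of Mirzakhani (see the problems collected in \cite{Wright}): how many simple closed geodesics of length at most $L$ does a hyperbolic surface carry in a given homology class?

Taken one at a time, the two constraints are well understood. On a closed surface of genus $g$, the number of closed geodesics in a homology class, simple or not, is asymptotic to a multiple of $e^L/L^{g+1}$ (Phillips--Sarnak \cite{PS}, Katsuda--Sunada \cite{KS}). For the simple geodesics of all classes together, on a surface $S$ of genus $g$ with $n$ cusps, Mirzakhani \cite{Mir} obtained an asymptotic $cL^h$, where
$$h=6g-6+2n .$$
On the once-punctured torus, each primitive class contains exactly one simple closed geodesic \cite{MR}. We leave this case aside, and assume that $g\ge1$ and $h\ge4$.

Let $x\in H_1(S,\Z)$ be the class of an oriented non-separating simple closed curve. When $S$ is closed, these are exactly the primitive classes. For a hyperbolic metric $X$ of finite area, let $N_X(L,x)$ be the number of oriented simple closed geodesics of length at most $L$ in the class $x$. This function is the subject of a recent preprint of Patsankov \cite{Pat}. As far as we know, the existence of a growth exponent was open, and no upper bound saved a power of $L$ on Mirzakhani's.

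The curves to be counted form one orbit of the stabilizer $\Gamma$ of $x$ in the mapping class group, and $\Gamma$ has infinite index. For such subgroups, Yang \cite{Yang} has studied the growth rate of orbits in Teichm\"uller space. Gekhtman and Ma \cite{GM} have obtained asymptotics for these orbits when the Bowen--Margulis measure is finite, which is not known for $\Gamma$. Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{main}} {\em There is a number $\delta$, depending only on $g$ and $n$, with
$$h-1<\delta<h,$$
such that the following hold for all $X$ and $x$.
\begin{enumerate}
\item For every $r>0$, $N_X(rL,x)/N_X(L,x)\to r^\delta$ as $L\to\infty$. In particular $N_X(L,x)=L^{\delta+o(1)}$.
\item The ratio $N_X(L,x)/L^\delta$ has a finite limit. This limit is either positive for all $(X,x)$ or zero for all $(X,x)$.
\item $N_X(L,x)\le C_XL^\delta$ for all $L$, with $C_X$ independent of $x$.
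\end{enumerate}}

Thus no formula $cL^k(\log L)^\beta$ with an integer $k$ can hold, and the cost of prescribing the class is less than one power of $L$, whatever the genus. (A non-integer exponent was found by Magee \cite{Magee} for one-sided curves on the thrice-punctured projective plane.) Curves with self-intersections, of a fixed topological type, have the same order of growth (Proposition \ref{types}). We identify $\delta$ with a spectral quantity, but we do not compute it, and we do not decide which alternative holds in (2).

The method comes from Schapira's work \cite{Sch} on horocycles in infinite volume. She views a leaf of the horocyclic foliation as a transverse measure. She proves equidistribution for one well-chosen family of measures on the leaves, a Haar system, and then removes that family to obtain a ratio theorem for the transverse measure. In our setting the foliation is the horospherical foliation of the space $\Q$ of quadratic differentials, and the curves in the class $x$ form a transverse measure on the space $\ML$ of measured laminations. We choose the Haar system attached to the Masur--Veech measure, because it gives access to the representation of $\SL$ on $L^2(\Gamma\bs\Q)$.

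In \cite{Sch} the limit is identified by Roblin's classification of transverse measures. The classification available here \cite{CK} concerns recurrent laminations, and we do not know that our limits are carried by them. We use spectral theory instead. It provides a number $\kappa=h-\delta$ in $(0,1)$ and a normalizing function $A(t)=e^{-\kappa t+o(t)}$. Put
$$\nu_t=e^{-ht}\sum_{\gamma\text{ simple},\ [\gamma]=x}\mathbf 1_{e^{-t}\gamma},$$
where $\mathbf 1_c$ is the Dirac mass at $c$.

\medskip\noindent
{\bf Theorem \ref{transverse}} {\em The measures $\nu_t/A(t)$, $t\ge0$, are relatively compact in the vague topology of $\ML\setminus\{0\}$, and their limit points as $t\to\infty$ are homogeneous of degree $\delta$. Moreover $e^{\kappa t}\nu_t$ converges.}

\medskip
The inequality $\delta>h-1$ is what makes the spectral theory effective, since it forces complementary series to occur in $L^2(\Gamma\bs\Q)$. It is proved by the argument of Dal'bo, Otal and Peign\'e \cite{DOP} on divergent parabolic subgroups. The link between the exponent and the spectrum is modelled on the classical one for hyperbolic manifolds \cite{Sul}, and our use of spherical functions follows Avila and Gou\"ezel \cite{AG}.

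Section \ref{prelim} contains the preliminaries. Section \ref{corr} treats the correlations of the Masur--Veech measure on $\Gamma\bs\Q$. We pass from these to transverse measures in Section \ref{trans}, and to hyperbolic lengths in Section \ref{hyp}.

\section{Preliminaries}\label{prelim}

\subsection{Curves, laminations and mapping classes}

Let $\Mod$ be the group of orientation-preserving mapping classes of $S$. Curves are primitive, non-peripheral, and taken up to free homotopy. We write $u\lesssim v$ if $u\le Cv$ for a constant $C$, and $u\asymp v$ if also $v\lesssim u$.

Fix a finite sum $c_0$ of simple closed curves that fills $S$. Let $\C$ be the cone of geodesic currents formed by $\ML$ and by the rays through the $\Mod$-orbits of $c_0$ and of finitely many other multicurves, namely those that we shall count. This cone is closed and its projectivization is compact. The intersection number $i$ and the hyperbolic lengths $\ell_X$ are continuous on it \cite{Bon,ES}. For $c,c'\in\C$ and $\phi\in\Mod$, set
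$$\|c\|=i(c,c_0),\qquad \|\phi\|=\|\phi c_0\|,\qquad d(c,c')=\sup_{\zeta\in\C,\ \|\zeta\|\le1}|i(c,\zeta)-i(c',\zeta)|.$$
Then $\|\phi^{-1}\|=\|\phi\|\ge1$, and only finitely many $\phi$ have norm below a given bound. The function $d$ is continuous, and on $\ML$ it is a distance defining the usual topology. By compactness, $\ell_X\asymp\|\cdot\|$ and $i(c,c')\lesssim\|c\|\,\|c'\|$. Hence
\begin{equation}\label{lip}
\|\phi c\|\lesssim\|\phi\|\,\|c\|,\qquad d(\phi c,\phi c')\lesssim\|\phi\|\,d(c,c').
\end{equation}

A pair $(c,c')\in\C^2$ {\em fills} if $i(c,\zeta)+i(c',\zeta)>0$ for all non-zero $\zeta\in\ML$. This condition is open. When $(c,c')$ stays in a compact set of filling pairs, we have $i(c,\zeta)+i(c',\zeta)\asymp\|\zeta\|$ for $\zeta\in\ML$. Applying this to the components of $\phi^{-1}c_0$ gives
\begin{equation}\label{proper}
\|\phi c\|+\|\phi c'\|\asymp\|\phi\| .
\end{equation}
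In particular, $\Mod$ acts properly on the set of filling pairs.

\begin{lem}\label{adapted}
Let $\gamma$ be a finite ordered family of distinct oriented curves. Every $\gamma'\in\Mod\cdot\gamma$ can be written as $\phi\gamma$ with $\|\phi\|\lesssim\|\gamma'\|$.
\end{lem}

\begin{proof}
Fix a hyperbolic metric, and let $G$ and $G_0$ be the graphs traced by the geodesic representatives of $\gamma'$ and $c_0$. The number of crossings of $G$ is bounded in terms of $\gamma$, and so is the number of components of $S\setminus G$. The graph $G\cup G_0$ is connected, and its faces are discs or once-punctured discs.

As long as it is possible, erase an edge not contained in $G$ which either has a free end, or separates two distinct faces of which at least one is unpunctured. The faces remain discs or once-punctured discs. In the final graph $G'$, each component of $S\setminus G$ contains either a single face or only punctured faces. So $G'$ has boundedly many faces. It has no free end, so by Euler's formula it has boundedly many edges once the vertices of valence two are ignored. Therefore the pairs $(G',\gamma')$, where $\gamma'$ is seen as a family of edge paths, fall into finitely many classes under orientation-preserving homeomorphisms.

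Choose a model $(G_j,\phi_j\gamma)$ in each class, and homotope $\phi_jc_0$ to a family of edge paths in $G_j$. If $\phi'$ carries this model to $(G',\gamma')$, then $\phi=\phi'\phi_j$ sends $\gamma$ to $\gamma'$. It sends $c_0$ to a family of paths in $G'$ with a bounded number of edges. The total length of $G'$ is at most $\ell_X(\gamma')+\ell_X(c_0)\lesssim\|\gamma'\|$, and the lemma follows.
\end{proof}

From now on, $\gamma_0$ is an oriented non-separating simple closed curve and $x$ is its homology class. We denote by $\Gamma$ the stabilizer of $x$ in $\Mod$, and by $P\subset\Gamma$ the stabilizer of $\gamma_0$. The simple curves in the class $x$ are non-separating, so they form the orbit $\Gamma\gamma_0$. As $x\ne-x$, they remain distinct when their orientations are forgotten.

\begin{lem}\label{twist}
If $\lambda\in\ML$ and $(\gamma_0,\lambda)$ does not fill, then infinitely many elements of $P$ fix $\lambda$.
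\end{lem}

\begin{proof}
There is a minimal measured lamination $\zeta$ with $i(\zeta,\gamma_0)=i(\zeta,\lambda)=0$. If $\zeta$ is a closed curve, call it $\alpha$. Otherwise the subsurface that it fills is proper, because $i(\zeta,\gamma_0)=0$, and we take for $\alpha$ a non-peripheral boundary component of this subsurface. In both cases $i(\alpha,\gamma_0)=i(\alpha,\lambda)=0$, and the powers of the Dehn twist along $\alpha$ have the required property.
\end{proof}

Dehn twists along separating curves act trivially on homology, and $S$ contains two separating curves that fill. By Thurston's construction \cite{Th}, $\Gamma$ therefore contains a pseudo-Anosov element $f$. Let $\xi_1,\xi_2$ be its attracting and repelling laminations, normalized by $\|\xi_j\|=1$. They are filling and uniquely ergodic, so $(\xi_j,c)$ fills as soon as $i(\xi_j,c)>0$. If a non-zero $c\in\C$ is proportional to neither of them, then $f^Nc/\|f^Nc\|$ tends to $\xi_1$ as $N\to+\infty$, and to $\xi_2$ as $N\to-\infty$. The next lemma plays the part of the extension lemma of \cite{Yang}.

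\begin{lem}\label{align}
There are $b>0$, compact neighbourhoods $V_1,V_2$ of $\xi_1,\xi_2$ in $\C\setminus\{0\}$, and a compact set $D_0$ of filling pairs with the following property. For each $\phi\in\Mod$ there are $j,k\in\{1,2\}$ such that, for all $c\in V_j$ and $c'\in V_k$,
$$i(c,\phi c')\ge b\|\phi\|,\qquad \big(c,\phi c'/\|\phi\|\big)\in D_0,\qquad\big(c',\phi^{-1}c/\|\phi\|\big)\in D_0 .$$
\end{lem}

\begin{proof}
The pair $(\xi_1,\xi_2)$ fills, so $\sum_{j,k}i(\xi_j,\phi\xi_k)\asymp\|\phi\xi_1\|+\|\phi\xi_2\|\asymp\|\phi\|$. Thus one of the four terms is at least $2b\|\phi\|$, for some fixed $b>0$. By (\ref{lip}), the first inequality holds once $V_1$ and $V_2$ are small enough. In particular it holds when $c=\xi_j$ or $c'=\xi_k$. Hence $\phi c'/\|\phi\|\in W_j$ and $\phi^{-1}c/\|\phi\|\in W_k$, where
$$W_j=\{\zeta\in\C:\ \|\zeta\|\le C,\ i(\xi_j,\zeta)\ge b\}$$
for a suitable constant $C$. The compact set $\{\xi_j\}\times W_j$ consists of filling pairs. So does $V_j\times W_j$ after shrinking $V_j$, and we take $D_0=\bigcup_jV_j\times W_j$.
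\end{proof}

\subsection{The horospherical foliation}

The space of unit area quadratic differentials over Teichm\"uller space is identified \cite{GaM} with
$$\Q=\{(\xi,\lambda)\in\ML^2:\ (\xi,\lambda)\text{ fills},\ i(\xi,\lambda)=1\}.$$
It carries an action of $\SL$ commuting with $\Mod$, in which the Teichm\"uller flow is $a_t(\xi,\lambda)=(e^{-t}\xi,e^t\lambda)$. The leaves of the horospherical foliation are the sets $\{\xi\}\times H(\xi)$, where $H(\xi)=\{\lambda:(\xi,\lambda)\in\Q\}$. A transverse invariant measure is thus a Radon measure on $\ML\setminus\{0\}$.

A measure $\omega$ on a cone is {\em homogeneous of degree} $s$ if $\omega(rE)=r^s\omega(E)$ for all $r>0$. The Thurston measure $\mu$ on $\ML$ is $\Mod$-invariant, homogeneous of degree $h$, and has full support. It defines a Haar system
$$\mu_\xi(E)=\mu\big((0,1]\cdot E\big),\qquad E\subset H(\xi).$$
Any two of these measures are related by radial projection: where $\lambda\mapsto\lambda/i(\xi',\lambda)$ maps $H(\xi)$ into $H(\xi')$, it pulls $\mu_{\xi'}$ back to $i(\xi',\lambda)^{-h}d\mu_\xi(\lambda)$. By the invariance and homogeneity of $\mu$, we also have, uniformly in $\xi$, $\phi$ and $r$,
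\begin{equation}\label{small}
\mu_\xi\{\lambda:\ \|\phi^{-1}\lambda\|\le r\}\lesssim r^h .
\end{equation}
The product $m=\int\mu_\xi\,d\mu(\xi)$ is a multiple of the Masur--Veech measure \cite{ABEM,Mir2}. It is $\SL$-invariant, and on $\Mod\bs\Q$ it is finite and ergodic.

For $F\in C_c(\Q)$, put $F^\Gamma=\sum_{\phi\in\Gamma}F\circ\phi$. We normalize the measure on $\Gamma\bs\Q$ by $\int F^\Gamma dm=\int_\Q F\,dm$, and write $\langle\cdot,\cdot\rangle$ for the scalar product of $L^2(\Gamma\bs\Q,m)$. We shall use three known results.

\begin{theo}[Avila--Resende \cite{AR}; see also \cite{AG}]\label{gap}
The representation of $\SL$ on the functions of mean zero in $L^2(\Mod\bs\Q,m)$ has no almost invariant vectors.
\end{theo}

Let $\bar S$ be $S$ with its punctures filled in. Let $|v|_q$ be the Hodge norm of $v\in H_1(\bar S,\R)$ on the Riemann surface underlying $q$. The function $t\mapsto\log|v|_{a_tq}$ is $1$-Lipschitz \cite{Forni}.

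\begin{theo}[Trevi\~no \cite{Tre}, after Forni \cite{Forni}]\label{lyap}
For $m$-almost every $q$ and every non-zero $v\in H_1(\bar S,\R)$, the Lyapunov exponent $\lim_{t\to+\infty}\frac1t\log|v|_{a_tq}$ is non-zero.
\end{theo}

The third result concerns a unitary representation of $\mathrm{PSL}(2,\R)$ without almost invariant vectors. It is the sum of a tempered part and a direct integral of multiples of the complementary series $\pi_s$, for $s$ in some interval $[\kappa_0,1)$ with $\kappa_0>0$. We index these series so that the spherical function of $\pi_s$ decays like $e^{-st}$ along $a_t$. A vector has {\em weight} $k$ if the rotation group acts on it by its $k$-th character. Given vectors $F,G$ of weights $k,l$, pairing their components in the multiplicity spaces defines a complex measure $\sigma_{F,G}$ on $[\kappa_0,1)$. The measure $\sigma_F=\sigma_{F,F}$ is the spectral measure of $F$, and the Cauchy--Schwarz inequality holds between $|\sigma_{F,G}|$, $\sigma_F$ and $\sigma_G$.

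\begin{theo}[Bargmann \cite{Bar}, Ratner \cite{Rat}]\label{coef}
There are continuous, nowhere vanishing functions $c_{kl}$ on $(0,1)$, with $c_{kk}$ real and $c_{00}>0$, such that for $0<s_2<s_1<1$ and $t\ge0$,
$$\langle F\circ a_t,G\rangle=\int_{s\le s_1}c_{kl}(s)\,e^{-st}\,d\sigma_{F,G}(s)+O\big(\|F\|_2\|G\|_2\,e^{-s_2t}\big).$$
The implied constant depends only on $\kappa_0,s_1,s_2,k,l$.
\end{theo}

The main term comes from the leading asymptotics of the matrix coefficients of $\pi_s$. The rest of the representation is covered by the decay estimate of \cite{Rat}.

\section{Correlations of the Masur--Veech measure}\label{corr}

Put $Z(t)=\#\{\phi\in\Gamma:\|\phi\|\le e^t\}$. In this section we show that the growth of $Z$ and the correlations on $\Gamma\bs\Q$ are governed by a single Laplace transform.

\begin{theo}\label{correlations}
There are $\kappa\in(0,1)$ and a finite positive measure $\sigma$ on $[\kappa,1]$, whose support contains $\kappa$, such that $A(t)=\int e^{-st}d\sigma(s)$ has the following properties.
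\begin{enumerate}
\item $Z(t)\lesssim e^{ht}A(t)$ for $t\ge0$, and $Z(t)\asymp e^{ht}A(t)$ for large $t$.
\item Let $F,G\in C_c(\Gamma\bs\Q)$ and $\rho(t)=\langle F\circ a_t,G\rangle$. As $t\to+\infty$, the function $e^{\kappa t}\rho(t)$ converges, and for every $u\in\R$,
$$\rho(t)=O(A(t)),\qquad\rho(t+u)-e^{-\kappa u}\rho(t)=o(A(t)).$$
\item Uniformly in $\phi_0\in\Mod$, we have $\#\{\phi\in\phi_0\Gamma:\|\phi\|\le e^t\}\lesssim e^{(h-\kappa)t}$.
\end{enumerate}
\end{theo}

Any function $A$ of this form satisfies, for $u\ge0$,
\begin{equation}\label{gauge}
e^{-u}A(t)\le A(t+u)\le A(t),\qquad A(t)=e^{-\kappa t+o(t)},\qquad e^{\kappa t}A(t)\downarrow\sigma(\{\kappa\}).
\end{equation}

The proof rests on four lemmas. The first two compare correlations with counts of mapping classes. The last two give $\kappa<1$ and $\kappa>0$.

\begin{lem}\label{upper}
Let $D\subset\Q$ be compact and $t\ge0$. If $q\in D$ and $\phi^{-1}a_tq\in D$, then $\|\phi\|\lesssim e^t$. Moreover $m(D\cap a_{-t}\phi D)\lesssim e^{-ht}$ for all $\phi\in\Mod$.
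\end{lem}

\begin{lem}\label{lower}
There is a compact set $D\subset\Q$ such that $m(D\cap a_{-t}\phi D)\gtrsim e^{-ht}$ whenever $\phi\in\Mod$ and $e^t\le\|\phi\|<e^{t+1}$.
\end{lem}

\begin{lem}\label{cusp}
The series $\sum_{\phi\in\Gamma}\|\phi\|^{-s}$ diverges for some $s>h-1$.
\end{lem}

\begin{lem}\label{noinv}
The representation of $\SL$ on $L^2(\Gamma\bs\Q,m)$ has no almost invariant vectors.
\end{lem}

\subsection{Proof of the theorem}

Choose a non-negative, rotation-invariant $F_0\in C_c(\Q)$ which is at least $1$ on the compact set of Lemma \ref{lower}. Put
$$R(t)=\langle F_0^\Gamma\circ a_t,F_0^\Gamma\rangle=\sum_{\phi\in\Gamma}\int_\Q F_0(\phi^{-1}a_tq)F_0(q)\,dm(q).$$
That lemma gives
\begin{equation}\label{shell}
\#\{\phi\in\Gamma:\ e^t\le\|\phi\|<e^{t+1}\}\lesssim e^{ht}R(t).
\end{equation}
By Lemma \ref{noinv}, we may apply Theorem \ref{coef}. Let $\sigma_0$ be the spectral measure of $F_0^\Gamma$ on $[\kappa_0,1)$. If it were zero, we would have $R(t)=O(e^{-st})$ for every $s<1$, and (\ref{shell}) would contradict Lemma \ref{cusp}. So $\kappa=\min\supp\sigma_0$ lies in $(0,1)$. Fix $\kappa<s_2<s_1<1$, and let $\sigma$ be the restriction of $c_{00}\sigma_0$ to $[\kappa,s_1]$. Then $R(t)=A(t)+O(e^{-s_2t})$, so that $R(t)\sim A(t)$.

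Summing (\ref{shell}) and using (\ref{gauge}), we get $Z(t)\lesssim e^{ht}A(t)$. Lemma \ref{upper} then gives, for $F,G\in C_c(\Gamma\bs\Q)$,
\begin{equation}\label{dom}
|\langle F\circ a_t,G\rangle|\lesssim\|F\|_\infty\|G\|_\infty\,e^{-ht}Z(t+C)\lesssim\|F\|_\infty\|G\|_\infty A(t),
\end{equation}
with constants depending only on a compact set containing the two supports. The case $F=G=F_0^\Gamma$ yields the lower bound for $Z$. This proves (1), and the first estimate in (2).

Suppose now that $F\in C_c(\Gamma\bs\Q)$ has weight $k$. The function $c_{kk}$ has constant sign and is bounded away from zero on $[\kappa_0,s_1]$. Theorem \ref{coef} and (\ref{dom}) therefore imply
\begin{equation}\label{specdom}
\int_{s\le s_1}e^{-st}\,d\sigma_F(s)\lesssim A(t).
\end{equation}
In particular $\sigma_F$ is carried by $[\kappa,1)$. Such vectors span a dense subspace, so no parameter $s<\kappa$ occurs in the representation.

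If $G\in C_c(\Gamma\bs\Q)$ has weight $l$, dominated convergence shows that $e^{\kappa t}\rho(t)$ tends to $c_{kl}(\kappa)\sigma_{F,G}(\{\kappa\})$. Next, for fixed $u$,
$$\rho(t+u)-e^{-\kappa u}\rho(t)=\int_{[\kappa,s_1]}c_{kl}(s)\,(e^{-su}-e^{-\kappa u})\,e^{-st}\,d\sigma_{F,G}(s)+O(e^{-s_2t}).$$
By Cauchy--Schwarz and (\ref{specdom}), the part $s\le\kappa+\eps$ of the integral is $O(\eps A(t))$. The remaining part is $O(e^{-(\kappa+\eps)t})=o(A(t))$. This proves (2) for vectors of pure weight.

Any function in $C_c(\Gamma\bs\Q)$ is the uniform limit of its Fej\'er means under the rotation group. These are finite sums of vectors of pure weight, supported in a fixed compact set. Since $e^{\kappa t}A(t)$ is bounded, (\ref{dom}) extends (2) to all $F$ and $G$.

For (3), Lemma \ref{lower} gives, as in (\ref{shell}),
$$\#\{\phi\in\phi_0\Gamma:\ e^t\le\|\phi\|<e^{t+1}\}\lesssim e^{ht}\,\langle F_0^\Gamma\circ a_t,(F_0\circ\phi_0)^\Gamma\rangle .$$
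The second vector has weight zero. The square of its norm is at most $\|F_0\|_1\sup\sum_{\phi\in\Mod}F_0\circ\phi$, which is finite and independent of $\phi_0$. Since no parameter below $\kappa$ occurs, the scalar product is $O(e^{-\kappa t})$ uniformly in $\phi_0$. Summing over $t$ proves (3). \qed

\subsection{Proofs of the lemmas}

\begin{proof}[Proof of Lemma \ref{upper}]
Write $q=(\xi,\lambda)$. The hypothesis gives $\|\phi^{-1}\xi\|\lesssim e^t$ and $\|\phi^{-1}\lambda\|\lesssim e^{-t}$. The first claim follows from (\ref{proper}). The second follows from (\ref{small}), by integration over the bounded set of possible $\xi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
Let $j,k$ be given by Lemma \ref{align}, and consider the points
$$q=\Big(\xi,\frac{\phi\lambda}{i(\xi,\phi\lambda)}\Big),\qquad\xi\in V_j\cap\ML,\quad\lambda\in V_k\cap\ML .$$
We have $i(\xi,\phi\lambda)\asymp\|\phi\|\asymp e^t$. Hence both $q$ and
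$$\phi^{-1}a_tq=\Big(e^{-t}\phi^{-1}\xi,\ \frac{e^t\lambda}{i(\xi,\phi\lambda)}\Big)$$
are obtained from pairs in $D_0$ by bounded rescalings of the two coordinates, and possibly by exchanging them. They therefore lie in a fixed compact set $D\subset\Q$. For given $\xi$, the cone over the second coordinates of these points contains $C^{-1}e^{-t}\phi(V_k\cap\ML)$, for a suitable constant $C$. So their $\mu_\xi$-measure is $\gtrsim e^{-ht}$. It remains to integrate over $V_j\cap\ML$, which has positive measure.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cusp}]
We first show that
\begin{equation}\label{div}
\sum_{p\in P}\|p\|^{-(h-1)}=\infty .
\end{equation}
The space of measured laminations of $S\setminus\gamma_0$ has dimension $h-2\ge2$. Let $\beta$ be a simple closed curve of this subsurface. By Mirzakhani's theorem \cite{Mir} applied to $S\setminus\gamma_0$, the orbit $P\beta$ contains $\gtrsim L^{h-2}$ curves $\beta'$ with $\|\beta'\|\le L$, for large $L$. Lemma \ref{adapted}, applied to $(\gamma_0,\beta)$, provides for each of them an element $p\in P$ with $p\beta=\beta'$ and $\|p\|\lesssim L$. Let $T$ be the Dehn twist along $\gamma_0$. For $|k|\le L$,
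$$\|T^kp\|\le\|p\|+|k|\,i(pc_0,\gamma_0)\,i(\gamma_0,c_0)=\|p\|+|k|\,\|\gamma_0\|^2\lesssim L .$$
The elements $T^kp$ are distinct for distinct $(k,\beta')$. So $P$ has $\gtrsim L^{h-1}$ elements of norm at most $L$, which proves (\ref{div}).

We now argue as in \cite{DOP}. Suppose that $\Sigma(s)=\sum_\Gamma\|\phi\|^{-s}$ is finite for all $s>h-1$, and consider Patterson's measures on $\C\setminus\{0\}$,
$$\omega_s=\frac1{\Sigma(s)}\sum_{\phi\in\Gamma}\int_0^\infty\mathbf 1_{r\phi c_0}\,s\,r^{s-1}dr .$$
They are $\Gamma$-invariant, homogeneous of degree $s$, and give mass $1$ to $B=\{\|c\|\le1\}$. The unit sphere of $\C$ is compact. So along a sequence $s\downarrow h-1$ they converge to a $\Gamma$-invariant measure $\omega$, homogeneous of degree $h-1$, with $\omega(B)=1$. Its support is an $f$-invariant closed cone, hence contains one of the $\xi_j$.

Let $V$ be a compact neighbourhood of this $\xi_j$ such that, for all $c\in V$, the pair $(\gamma_0,c)$ fills and $i(\gamma_0,c)>0$. Let $U=\R_{>0}V$. The group $P$ preserves $i(\gamma_0,\cdot)$ and acts properly on filling pairs. Therefore each point belongs to a bounded number of the cones $pU$, $p\in P$. On the other hand, by (\ref{lip}),
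$$\omega(B\cap pU)=\omega\{c\in U:\|pc\|\le1\}\gtrsim\|p\|^{-(h-1)}\,\omega(B\cap U),$$
and $\omega(B\cap U)>0$. Summing over $P$ contradicts (\ref{div}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{noinv}]
The principle, which goes back to Furstenberg and Guivarc'h, is to produce an invariant measure on a projective bundle. Suppose that $(F_N)$ is an almost invariant sequence of unit vectors. The probability measures $|F_N|^2m$ are then almost invariant in total variation. The image $\bar x$ of $x$ in $H_1(\bar S,\R)$ is non-zero and fixed by $\Gamma$. So $q\mapsto(q,[\bar x])$ induces an $\SL$-equivariant map
$$\Gamma\bs\Q\longrightarrow Y=\Mod\bs\big(\Q\times\mathbb P(H_1(\bar S,\R))\big),$$
where $\SL$ acts on the first factor. Let $\eta_N$ be the image of $|F_N|^2m$. Its projection to $\Mod\bs\Q$ is $u_N^2m$, where
$$u_N(q)^2=\sum_{\phi\in\Gamma\bs\Mod}|F_N(\phi q)|^2 .$$
By the triangle inequality in $\ell^2$, the $u_N$ are almost invariant unit vectors of $L^2(\Mod\bs\Q)$. They are non-negative, so by Theorem \ref{gap} they converge to a constant.

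As $Y\to\Mod\bs\Q$ is proper, a subsequence of $(\eta_N)$ converges to an $\SL$-invariant probability measure $\eta$ that projects to the normalized measure $m$. Since $m$ is ergodic, we may replace $\eta$ by an ergodic component with the same projection. By the Mautner phenomenon, $\eta$ is then ergodic for $(a_t)$. Put
$$\chi(t)=\int_Y\log\frac{|v|_{a_tq}}{|v|_q}\,d\eta(q,[v]).$$
Invariance under the flow gives $\chi(-1)=-\chi(1)$. The rotation by a quarter turn preserves $\eta$, does not change the underlying Riemann surface, and conjugates $a_1$ to $a_{-1}$. This gives $\chi(-1)=\chi(1)$. So $\chi(1)=0$, and Birkhoff's theorem shows that $\frac1t\log|v|_{a_tq}\to0$ for $\eta$-almost every $(q,[v])$. This contradicts Theorem \ref{lyap}.
\end{proof}

\section{The ratio theorem for transverse measures}\label{trans}

We now consider the transverse measures $\nu_t=e^{-ht}\sum_{\gamma\in\Gamma\gamma_0}\mathbf 1_{e^{-t}\gamma}$, and we set $\delta=h-\kappa$.

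\begin{theo}\label{transverse}
The measures $\nu_t/A(t)$, $t\ge0$, are relatively compact in the vague topology of $\ML\setminus\{0\}$, and their limit points as $t\to\infty$ are homogeneous of degree $\delta$. Moreover $e^{\kappa t}\nu_t$ converges.
\end{theo}

\begin{proof}
Fix a real function $\psi\in C_c(\ML\setminus\{0\})$. As in \cite{Sch}, we lift it to the total space of the foliation by means of the Haar system. Choose $F_1\ge0$ in $C_c(\Q)$ such that the continuous function $J(\xi)=\int F_1(\xi,\lambda)\,d\mu_\xi(\lambda)$ is positive on $\supp\psi$. Then $F=(\psi/J)F_1$ belongs to $C_c(\Q)$, and its integral on the leaf of $\xi$ is $\psi(\xi)$. By the homogeneity of $\mu$,
\begin{equation}\label{unfold}
\nu_t(\psi)=\sum_{\gamma\in\Gamma\gamma_0}\int_{H(\gamma)}F\big(a_t(\gamma,\lambda)\big)\,d\mu_\gamma(\lambda).
\end{equation}
This is the integral of $F^\Gamma\circ a_t$ over the leaf of $\gamma_0$ in $\Gamma\bs\Q$. For $w\in C_c(H(\gamma_0))$, define its truncation
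$$I_w(t)=\int_{H(\gamma_0)}w(\lambda)\,F^\Gamma\big(a_t(\gamma_0,\lambda)\big)\,d\mu_{\gamma_0}(\lambda).$$
We need two approximations. In both, the error has to be small relative to the exponentially small quantity $A(t)$. The first takes the place of the non-divergence theorem used in \cite{Sch}. The second is the thickening argument of Margulis.

\begin{lem}\label{tail}
For every $\eps>0$, there is $w\in C_c(H(\gamma_0))$ such that $|\nu_t(\psi)-I_w(t)|\le\eps A(t)$ for all $t\ge0$.
\end{lem}

\begin{lem}\label{thick}
For every $w\in C_c(H(\gamma_0))$ and every $\eps>0$, there is $G\in C_c(\Q)$ such that $|I_w(t)-\langle F^\Gamma\circ a_t,G^\Gamma\rangle|\le\eps A(t)$ for all $t\ge0$.
\end{lem}

Combine these lemmas with Theorem \ref{correlations}(2) and (\ref{gauge}). We find that $e^{\kappa t}\nu_t(\psi)$ converges, and that
$$\nu_t(\psi)=O(A(t)),\qquad\nu_{t+u}(\psi)-e^{-\kappa u}\nu_t(\psi)=o(A(t)).$$
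The first estimate gives relative compactness. By definition, $\nu_{t+u}(\psi)=e^{-hu}\nu_t(\psi(e^{-u}\cdot))$. So the second estimate shows that every limit point $\omega$ satisfies $\omega(\psi(e^{-u}\cdot))=e^{(h-\kappa)u}\omega(\psi)$, which is the required homogeneity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
Let $\gamma\in\Gamma\gamma_0$ and $\lambda\in H(\gamma)$ satisfy $a_t(\gamma,\lambda)\in\supp F$. Then $\|\gamma\|\lesssim e^t$ and $\|\lambda\|\lesssim e^{-t}$. By Lemma \ref{adapted}, there is $\phi_\gamma$ with $\phi_\gamma\gamma_0=\gamma$ and $\|\phi_\gamma\|\lesssim e^t$. It belongs to $\Gamma$, because $\gamma$ and $\gamma_0$ are homologous. By (\ref{lip}), $\phi_\gamma^{-1}\lambda$ lies in the compact set
$$K=\{\lambda'\in\ML:\ i(\gamma_0,\lambda')=1,\ \|\lambda'\|\le C_1\},$$
where $C_1$ depends only on $F$.

Fix an integer $M$. Let $E$ be the set of $\lambda'\in K$ for which fewer than $M$ elements $p\in P$ satisfy $\|p^{-1}\lambda'\|<2C_1$. This set is closed. By Lemma \ref{twist}, it is contained in $H(\gamma_0)$. Since $P$ acts properly on $H(\gamma_0)$, there is $w\ge0$ in $C_c(H(\gamma_0))$ such that $w^P=\sum_{p\in P}w\circ p$ is at most $1$ everywhere and equal to $1$ on $E$. Grouping the elements of $\Gamma$ in cosets of $P$, we obtain
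$$I_w(t)=\sum_{\gamma\in\Gamma\gamma_0}\int_{H(\gamma)}w^P(\phi_\gamma^{-1}\lambda)\,F\big(a_t(\gamma,\lambda)\big)\,d\mu_\gamma(\lambda).$$
Call $\gamma$ {\em bad} if there is $\lambda$ with $a_t(\gamma,\lambda)\in\supp F$ and $\phi_\gamma^{-1}\lambda\notin E$. Only bad curves contribute to the difference with (\ref{unfold}). By (\ref{small}), each of them contributes $O(e^{-ht})$.

Let $\gamma$ be bad, and let $\lambda$ be as in the definition. There are at least $M$ elements $\phi\in\phi_\gamma P$ with $\|\phi^{-1}\lambda\|<2C_1$. Applying (\ref{proper}) to the pair $(e^{-t}\gamma,e^t\lambda)\in\supp F$, we see that each of them satisfies
$$\|\phi\|\asymp e^{-t}\|\gamma_0\|+e^t\|\phi^{-1}\lambda\|\lesssim e^t,$$
with a constant independent of $M$. Distinct curves correspond to distinct cosets, so there are at most $Z(t+C)/M$ bad curves. By Theorem \ref{correlations}(1), we get $|\nu_t(\psi)-I_w(t)|\lesssim A(t)/M$, again with a constant independent of $M$. It suffices to take $M$ large.
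\end{proof}

\begin{proof}[Proof of Lemma \ref{thick}]
Let $\theta\ge0$ be a continuous function on $\ML$ with $\int\theta\,d\mu=1$, supported in the ball of centre $\gamma_0$ and radius $r$ for the distance $d$. For $\xi\in\supp\theta$ and $\lambda\in\supp w$, put
$$q=(\gamma_0,\lambda),\qquad q'=\big(\xi,\lambda/i(\xi,\lambda)\big).$$
We have $i(\xi,\lambda)=1+O(r)$. For small $r$, all these points lie in a compact subset of $\Q$ independent of $r$. Define $G(q')=\theta(\xi)w(\lambda)$ at the points $q'$, and $G=0$ elsewhere. Then $G\in C_c(\Q)$, and
$$\langle F^\Gamma\circ a_t,G^\Gamma\rangle=\sum_{\phi\in\Gamma}\iint\theta(\xi)\,w(\lambda)\,i(\xi,\lambda)^{-h}F(\phi^{-1}a_tq')\,d\mu_{\gamma_0}(\lambda)\,d\mu(\xi).$$
The same expression, with $F(\phi^{-1}a_tq)$ in place of $i(\xi,\lambda)^{-h}F(\phi^{-1}a_tq')$, is $I_w(t)$.

Suppose that one of these two values is non-zero. Then $\|\phi\|\lesssim e^t$ by Lemma \ref{upper}, and $\|\phi^{-1}\lambda\|\lesssim e^{-t}$. By (\ref{lip}),
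$$d(e^{-t}\phi^{-1}\xi,\ e^{-t}\phi^{-1}\gamma_0)\lesssim r .$$
The second coordinates of $\phi^{-1}a_tq$ and $\phi^{-1}a_tq'$ are bounded and differ by a factor $1+O(r)$. Since $F$ is uniformly continuous, the two values differ by at most a quantity $\eps(r)$ which tends to $0$ with $r$, uniformly in $t$ and $\phi$.

At most $Z(t+C)$ elements $\phi$ are involved. For each of them, the relevant $\lambda$ have measure $O(e^{-ht})$ by (\ref{small}). The total error is therefore $\lesssim\eps(r)\,e^{-ht}Z(t+C)\lesssim\eps(r)A(t)$.
\end{proof}

\section{Hyperbolic metrics: geodesics in a homology class}\label{hyp}

To count geodesics we still have to know that the limit points in Theorem \ref{transverse} are not zero. This follows from the next statement, in which the curve need not be simple. When $S$ is closed, it applies to every curve which is non-trivial in homology, for a suitable $x$.

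\begin{prop}\label{types}
Let $\gamma$ be an oriented closed curve whose homology class is a non-zero multiple of $x$. For large $L$, the number of curves in $\Mod\cdot\gamma$ that are homologous to $\gamma$ and have $X$-length at most $L$ is $\asymp L^hA(\log L)$.
\end{prop}

\begin{proof}
These curves belong to the orbit $\Gamma\gamma$, and all the curves of this orbit are homologous to $\gamma$. By Lemma \ref{adapted}, their number is at most $Z(\log L+C)$. Theorem \ref{correlations}(1) gives the upper bound.

By the same theorem and (\ref{gauge}), there is $C_2$ such that, for large $L$, the set
$$\{\phi\in\Gamma:\ L/C_2<\|\phi\|\le L\}$$
has $\gtrsim L^hA(\log L)$ elements. At least a quarter of them share the same indices $(j,k)$ in Lemma \ref{align}, and we keep only those. Applying a power of $f$ to $\gamma$, we find $\gamma_k\in\Gamma\gamma$ with $\gamma_k/\|\gamma_k\|\in V_k$. The curves $\phi\gamma_k$ belong to $\Gamma\gamma$ and have length $\lesssim L$.

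Suppose that $\phi\gamma_k=\phi'\gamma_k$. Then $\phi'^{-1}\phi$ maps the pair $(\gamma_k,\phi^{-1}\xi_j/L)$ to the pair $(\gamma_k,\phi'^{-1}\xi_j/L)$. By Lemma \ref{align}, both lie in a compact set of filling pairs independent of $L$. So $\|\phi'^{-1}\phi\|$ is bounded, by (\ref{proper}). The map $\phi\mapsto\phi\gamma_k$ therefore has fibres of bounded size, and (\ref{gauge}) gives the lower bound.
\end{proof}

We can now prove the theorem announced in the introduction.

\begin{theo}\label{main}
There is a number $\delta$, depending only on $g$ and $n$, with $h-1<\delta<h$, such that the following hold for all $X$ and $x$.
\begin{enumerate}
\item For every $r>0$, $N_X(rL,x)/N_X(L,x)\to r^\delta$ as $L\to\infty$. In particular $N_X(L,x)=L^{\delta+o(1)}$.
\item The ratio $N_X(L,x)/L^\delta$ has a finite limit. This limit is either positive for all $(X,x)$ or zero for all $(X,x)$.
\item $N_X(L,x)\le C_XL^\delta$ for all $L$, with $C_X$ independent of $x$.
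\end{enumerate}
\end{theo}

\begin{proof}
Take $\delta=h-\kappa$. The classes $x$ form a single $\Mod$-orbit, and $N_X(L,\phi x)=N_{\phi^{-1}X}(L,x)$. So it is enough to prove (1) and (2) for one class $x$ and all $X$. With $L=e^t$, we have
$$e^{-ht}N_X(rL,x)=\nu_t\{\ell_X\le r\}.$$
Lemma \ref{adapted}, Theorem \ref{correlations}(1) and (\ref{gauge}) give $\nu_t\{\ell_X\le\eps\}\lesssim\eps^{h-1}A(t)$ for $\eps\le1$. Thus the measures $\nu_t/A(t)$ lose no mass at the origin.

Let $t\to\infty$ along a sequence for which $\nu_t/A(t)$ converges to a measure $\omega$. By Theorem \ref{transverse}, $\omega$ is homogeneous of degree $\delta$, so it does not charge the level sets of $\ell_X$. Along this sequence, for all $r>0$,
$$\frac{N_X(rL,x)}{L^hA(\log L)}\longrightarrow r^\delta\,\omega\{\ell_X\le1\}.$$
The right-hand side is positive, by Proposition \ref{types}. Dividing by the case $r=1$ gives a limit that does not depend on the sequence, which proves the first part of (1). The second part follows from Proposition \ref{types} and (\ref{gauge}).

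If $\sigma(\{\kappa\})=0$, then $L^hA(\log L)=o(L^\delta)$, and the limit in (2) is zero. If $\sigma(\{\kappa\})>0$, then $L^hA(\log L)\sim\sigma(\{\kappa\})L^\delta$. In that case the convergence of $e^{\kappa t}\nu_t$ shows that $\omega$ is unique, and the limit in (2) is $\sigma(\{\kappa\})\,\omega\{\ell_X\le1\}>0$.

Finally, by Lemma \ref{adapted}, each simple curve of length at most $L$ in the class $\phi_0x$ is of the form $\phi\gamma_0$ with $\phi\in\phi_0\Gamma$ and $\|\phi\|\lesssim L$. So (3) follows from Theorem \ref{correlations}(3).
\end{proof}

\begin{rem}
The proof shows that $h-\delta$ is the least parameter $s$ for which the complementary series $\pi_s$ is weakly contained in $L^2(\Gamma\bs\Q)$. By (\ref{specdom}), the limit in (2) is positive exactly when $\pi_{h-\delta}$ is a subrepresentation. We leave open for which $(g,n)$ this happens.
\end{rem}

\end{document}
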